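\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\MM}{\mathbb M}
\newcommand{\e}{\operatorname{e}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\title[Multiplicative functions beyond the square-root barrier]{Almost uniform estimates for multiplicative functions beyond the square-root barrier}
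\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a multiplicative function with $|f|\le1$ that satisfies a Siegel--Walfisz condition, and let $\Delta(f;q,a)$ be the error term for its sum over $n\le x$, $n\equiv a\pmod q$. For $Q\le L\sqrt x$ with $1\le L\le\log x$, we prove
\[
 \sup_{a\in\Z}\sum_{\substack{Q<q\le2Q\\(q,a)=1}}|\Delta(f;q,a)|
 \ll x\,\frac{\log L+\log\log\log x}{\log\log x}.
\]
This is $o(x)$ for $Q\le\sqrt x(\log x)^{o(1)}$. Earlier unconditional estimates at or above $\sqrt x$ restrict either the size of $a$ or the factorization of $q$. We need neither restriction. For $Q\ll\sqrt x$ the class may even be chosen separately for each value of the $y$-rough part of $q$, where $y\to\infty$ arbitrarily slowly. The proof uses the multiplication table phenomenon to show that Kloosterman fractions with numerators of any size are orthogonal to every function of the product of the two variables. We also show that the saving in this orthogonality cannot exceed a power of a logarithm.
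\end{abstract}

\maketitle

\section{Introduction}

\subsection{Previous literature and new results}

Let $\cM$ be the class of multiplicative functions $f:\N\to\C$ with $|f|\le1$. Throughout, $x\ge100$, the notation $q\sim Q$ means $Q<q\le2Q$, and $\log_k$ is the $k$-fold iterated logarithm. For an arithmetic function $g$ and $(a,q)=1$, put
\[
 S(g;q,a)=\sum_{\substack{n\le x\\n\equiv a\,(q)}}g(n),\qquad
 \Delta(g;q,a)=S(g;q,a)-\frac1{\varphi(q)}\sum_{\substack{n\le x\\(n,q)=1}}g(n).
\]
For $f\in\cM$ and $Q\le x$, the sum of either quantity over $q\sim Q$ is trivially $O(x)$.

The Bombieri--Vinogradov theorem for the M\"obius function improves on this, with a maximum over $a$ for each $q$, when $Q\le\sqrt x/(\log x)^B$. Granville and Shao \cite[Corollary~1.1]{GS} proved a version for a wide subclass of $\cM$ when $Q\le x^{1/2-\delta}$. At $Q=\sqrt x$ the large sieve gives no saving, and neither does the estimate $S(\mu;q,a)\ll x^{1/2+o(1)}$ supplied by the Generalized Riemann Hypothesis. Harper \cite{Harper} made a conjecture on character sums that would pass this barrier by a slowly growing factor. Wang and Xu \cite{WX} obtained such a conclusion for the Liouville function under hypotheses that include the Ratios Conjecture.

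The unconditional results beyond the barrier are of two kinds. In the first, typified by the work of Bombieri, Friedlander and Iwaniec \cite{BFI} on primes, the class is represented by one integer $a$ of restricted size. Green \cite{Green} treated $f\in\cM$ for fixed $a$ and prime moduli up to $x^{20/39-\delta}$. Granville and Shao \cite[Theorem~1.8]{GS} allowed all moduli in that range and $1\le|a|\ll Q$. Fouvry and Radziwi\l\l\ \cite[Corollary~1.3]{FR} reached $Q\le x^{17/33-\delta}$ with $1\le|a|\le x/12$, and Wright \cite{Wright} has since widened the ranges in their convolution estimate.

In the second kind, $a$ is unrestricted but the moduli must factor conveniently. Following Zhang \cite{Zhang}, the Polymath project \cite{Polymath} proved an estimate for primes that is uniform in $a\in\Z$, for $x^\delta$-smooth moduli. Maynard \cite[Theorems~1.1 and~1.2]{Maynard} obtained complete or almost complete uniformity for moduli with divisors of prescribed sizes.

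This leaves the question whether both restrictions can be dropped, that is, whether
\begin{equation}\label{eq:question}
 \sup_{a\in\Z}\sum_{\substack{q\sim Q\\(q,a)=1}}|\Delta(f;q,a)|=o(x)
\end{equation}
holds at or beyond $Q=\sqrt x$. As far as we know, this was open even for $f=\mu$ and $Q=\sqrt x$. We prove \eqref{eq:question} for $Q\le\sqrt x(\log x)^{o(1)}$, and in fact allow the class to vary with $q$.

For $y\ge1$, an integer is \emph{$y$-smooth} if all its prime factors are at most $y$, and \emph{$y$-rough} if all exceed $y$. Write $q=u_y(q)s_y(q)$ with $u_y(q)$ smooth and $s_y(q)$ rough. For a function $E(q,a)$ of a modulus and a reduced class, define
\begin{equation}\label{eq:norm}
 \|E\|_{Q,y}=\sum_{s\ y\text{-rough}}\ \sup_{a\in\Z}
 \sum_{\substack{u\ y\text{-smooth}\\us\sim Q,\ (a,us)=1}}|E(us,a)|.
\end{equation}
This is nonincreasing in $y$. For $y=1$ it equals $\sum_{q\sim Q}\max_{(a,q)=1}|E(q,a)|$. For every $y$ it dominates the expression with a single supremum outside the sum, as in \eqref{eq:question}.

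Our main estimate holds for all $f\in\cM$. As in \cite{GS}, it compares a progression with the one obtained by keeping only the smooth part of the modulus. For $R\ge2$ put
\begin{equation}\label{eq:ER}
 E_R(f;q,a)=S(f;q,a)-\frac{u_R(q)}q\,S(f;u_R(q),a).
\end{equation}

\begin{theorem}\label{thm:main}
Suppose that
\begin{equation}\label{eq:ranges}
 100\le y\le x,\qquad1\le L\le\log y,\qquad1\le Q\le L\sqrt x.
\end{equation}
For every $f\in\cM$ and $R\ge2$,
\[
 \|E_R(f)\|_{Q,y}\ll x\Big(R^{-1/25}+\frac{\log L+\log_3y}{\log_2y}\Big),
\]
with an absolute implied constant.
\end{theorem}

\begin{corollary}\label{cor:SW}
Assume \eqref{eq:ranges}, and let $A\ge1$. Let $f\in\cM$ satisfy $|\Delta(f;r,a)|\le Ax/\log x$ whenever $r\le\sqrt{\log x}$ and $(a,r)=1$. Then
\[
 \|\Delta(f)\|_{Q,y}\ll_Ax\,\frac{\log L+\log_3y}{\log_2y}.
\]
\end{corollary}

The case $y=x$ gives the estimate in the abstract, and hence \eqref{eq:question}. Some hypothesis on small moduli is needed, as a nonprincipal character modulo $3$ shows. For the M\"obius function we can also sum over all the dyadic ranges.

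\begin{corollary}\label{cor:mu}
For $K\ge1$ and $1\le L\le\log x$,
\begin{align}
 \sum_{q\le\sqrt x/K}\max_{(a,q)=1}|S(\mu;q,a)|
 &\ll x\big(K^{-1/25}+(\log x)^{-1/6}\big),\label{eq:mu1}\\
 \sup_{a\in\Z}\sum_{\substack{q\le L\sqrt x\\(q,a)=1}}|S(\mu;q,a)|
 &\ll x\,\frac{(\log L+\log_3x)^2}{\log_2x}.\label{eq:mu2}
\end{align}
\end{corollary}

\subsection{Comparison and the range of uniformity}

For $|a|\le x/12$, the results of \cite{FR} reach much larger moduli than ours and save more. Our gain is in the uniformity. The integer $a$ in \eqref{eq:question} matters modulo the least common multiple of the moduli, which is exponentially large in $Q$. The methods of \cite{Green,GS,FR} use the bounds for Kloosterman fractions in \cite{DFI,BC}, and these become trivial once $|a|$ exceeds a fixed power of $x$.

For bounded $L$, Corollary~\ref{cor:SW} gives $o(x)$ as soon as $y\to\infty$, however slowly. Apart from a proportion $O(1/\log y)$ of the moduli, the variable $u$ in \eqref{eq:norm} is at most $y^{\log y}$. Thus only an arbitrarily short sum separates our estimate from the one with a maximum for every modulus. The shape of \eqref{eq:norm} is close to Maynard's ``almost uniform'' estimate \cite[Theorem~1.2]{Maynard}, in which the inner variable has the size of a power of $x$.

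We do not remove this short sum. With a separate maximum for every $q$ we reach only $Q=o(\sqrt x)$, in \eqref{eq:mu1}. Our estimates also say nothing about primes in progressions, or about sets of moduli as sparse as the primes.

\subsection{Overview of the proof}

We expand a progression in Ramanujan sums and extract a prime factor from the summation variable. The reduction of multiplicative functions to such bilinear sums goes back to Daboussi, to Montgomery and Vaughan \cite{MV}, and to K\'atai \cite{Katai}; see also \cite{BSZ}. We use Ramar\'e's identity, as in \cite{Green}, and more than one range of primes, as in \cite{MR}. The large sieve then handles denominators a little below $\sqrt x$.

For the remaining denominators, Cauchy--Schwarz leads to counting the integers that lie in two progressions. The error in this count involves a Kloosterman fraction $c\bar v/v'$, together with a phase about which we know only that it depends on the product $vv'$. A typical product $vv'$ has many other factorizations of the same shape. This is the phenomenon behind Erd\H os's multiplication table theorem \cite{Erdos,Ford}, and Proposition~\ref{prop:key} finds cancellation among these factorizations. The use of the Chinese remainder theorem and of many prime factors to obtain a logarithmic saving is due to Hooley \cite{Hooley}; see also Kowalski and Soundararajan \cite{KS}.

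\subsection{Notation}

We write $\e(t)=\exp(2\pi it)$. The letter $p$ denotes a prime, and $\omega(n)$ is the number of distinct prime factors of $n$. In a fraction $\bar v/k$, the bar denotes an inverse modulo $k$. A star restricts a sum to reduced residues. A sequence is \emph{$1$-bounded} if its terms have modulus at most $1$. Implied constants are absolute unless a subscript is shown.

The Ramanujan sum is $c_d(n)=\sum^*_{b\bmod d}\e(bn/d)=\sum_{k\mid(d,n)}k\mu(d/k)$. With
\[
 T(g;d,a)=\frac1d\sum_{n\le x}g(n)c_d(n-a),
\]
we have
\begin{equation}\label{eq:ST}
 S(g;q,a)=\sum_{d\mid q}\frac dq\,T(g;d,a),\qquad
 T(g;d,a)=\sum_{j\mid d}\frac{\mu(j)}j\,S(g;d/j,a).
\end{equation}
For a periodic function $\Phi$ on $\Z$, let $\MM(\Phi)$ be its mean value, and put
\[
 \rho_X(\Phi)=\sum_{1\le m\le X}\Phi(m)-X\,\MM(\Phi).
\]
If $\cA$ is a residue class or is empty, then $|\rho_X(\ind_\cA)|\le1$. We often use $\sum_{j\sim J}1/j\le1$, valid for all $J>0$.

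\subsection{Organization of the paper}

Section~\ref{sec:prelim} lists the results we quote, and Section~\ref{sec:small} treats denominators below the barrier. The estimate for Kloosterman fractions is proved in Section~\ref{sec:key}, discussed in Section~\ref{sec:mechanism}, and applied in Section~\ref{sec:top}. The main results follow in Section~\ref{sec:proofs}. Section~\ref{sec:limit} records a limitation of the method.

\section{Preliminaries and imported estimates}\label{sec:prelim}

\begin{lemma}\label{lem:sieve}
Let $z\ge2$, and let $\cP$ be a set of primes not exceeding $z$. If $(a,q)=1$ and $X\ge qz$, then
\begin{equation}\label{eq:sieve}
 \#\{n\le X:\ n\equiv a\ (q),\ p\nmid n\text{ for all }p\in\cP\}
 \ll\frac X{\varphi(q)}\exp\Big(-\sum_{p\in\cP}\frac1p\Big).
\end{equation}
For all $X\ge1$ and $Z\ge2$,
\begin{equation}\label{eq:smoothpart}
 \#\{n\le X:\ u_z(n)>Z\}\ll X\frac{\log z}{\log Z}.
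\end{equation}
\end{lemma}

\begin{proof}
The first bound is the upper-bound sieve \cite[Theorem~2.2]{HR}, applied with the primes of $\cP$ that do not divide $q$. The second follows from
$\sum_{n\le X}\log u_z(n)\le X\sum_{p\le z}(\log p)/(p-1)\ll X\log z$.
\end{proof}

\begin{proposition}[Large sieve]\label{prop:LS}
For $X\ge1$, $D\ge1/2$ and complex numbers $\alpha_n$,
\begin{equation}\label{eq:LS}
 \sum_{d\sim D}\sideset{}{^*}\sum_{b\bmod d}\Big|\sum_{n\le X}\alpha_n\e(bn/d)\Big|^2
 \ll(X+D^2)\sum_{n\le X}|\alpha_n|^2.
\end{equation}
Consequently, if
\begin{equation}\label{eq:F}
 F(n)=\sum_{d\sim D}\frac{\gamma_d}d\,c_d(n-a_d),\qquad|\gamma_d|\le1,\quad a_d\in\Z,
\end{equation}
then
\begin{equation}\label{eq:F2}
 \sum_{n\le X}|F(n)|^2\ll(X+D^2)\sum_{d\sim D}\frac{|\gamma_d|^2}d\le X+D^2.
\end{equation}
\end{proposition}

\begin{proof}
For \eqref{eq:LS} see \cite[Theorem~7.7]{IK}. Its dual form, with coefficients $\gamma_d\e(-a_db/d)/d$, is \eqref{eq:F2}.
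\end{proof}

The next statement is \cite[Theorem~18]{Vaaler}, with weaker bounds on the coefficients. Put $\psi(t)=t-\lfloor t\rfloor-1/2$.

\begin{proposition}[Vaaler]\label{prop:Vaaler}
For each integer $H\ge1$ there are coefficients $|\xi_h|\le1$ and $0\le\eta_h\le1/H$ such that, for all real $t$,
\[
 \Big|\psi(t)-\sum_{0<|h|\le H}\xi_h\e(ht)\Big|\le\sum_{|h|\le H}\eta_h\e(ht).
\]
\end{proposition}

The last input is classical; see \cite{Wolke} or \cite[Section~17.2]{IK}. It is needed only for Corollary~\ref{cor:mu}.

\begin{proposition}[Bombieri--Vinogradov for $\mu$]\label{prop:BV}
There is an absolute constant $B$ such that
\[
 \sum_{q\le\sqrt x/(\log x)^B}\max_{(a,q)=1}|S(\mu;q,a)|\ll\frac x{(\log x)^3}.
\]
\end{proposition}

\section{Ramar\'e's identity and small denominators}\label{sec:small}

Let $\cP$ be the set of primes in $(P,P']$, where $2\le P<P'$. Write $\omega_\cP(n)$ for the number of $p\in\cP$ dividing $n$. For $f\in\cM$ put
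\[
 f_\cP(n)=f(n)\ind_{\omega_\cP(n)\ge1},\qquad
 \alpha_m=\frac{f(m)}{1+\omega_\cP(m)}.
\]
Note that $f-f_\cP\in\cM$.

\begin{lemma}\label{lem:ramare}
Let $F$ be as in \eqref{eq:F}. From the pairs $(p,m)$ with $p\in\cP$ and $pm\le x$, delete any collection whose products $pm$ take at most $\eta x$ values. If $\sum'$ runs over the remaining pairs, then
\[
 \sum_{n\le x}f_\cP(n)F(n)=\sideset{}{'}\sum_{p,m}f(p)\alpha_mF(pm)
 +O\Big(\sqrt{(\eta+1/P)\,x(x+D^2)}\Big).
\]
\end{lemma}

\begin{proof}
Unless $p^2\mid n$ for some $p\in\cP$, multiplicativity gives Ramar\'e's identity
$f_\cP(n)=\sum_{pm=n}f(p)\alpha_m$. There are $O(x/P)$ exceptions $n\le x$. For every $n$ we have $\sum_{pm=n}|\alpha_m|\le1$, because $1+\omega_\cP(m)\ge\omega_\cP(n)$. The coefficients of $F(n)$ on the two sides therefore differ by at most $2$, and only for $O((\eta+1/P)x)$ integers. Apply Cauchy--Schwarz and \eqref{eq:F2}.
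\end{proof}

\begin{lemma}\label{lem:middle}
Let $f\in\cM$, $2\le P<P'\le x^{1/4}$, and $P\le D\le\sqrt x/P$. Then
\[
 \|T(f_\cP)\|_{D,1}\ll x\big(P^{-1/12}+P^{-1/6}\log P'\big).
\]
\end{lemma}

\begin{proof}
The left side equals $\sum_{n\le x}f_\cP(n)F(n)$ for some $F$ as in \eqref{eq:F} with $(a_d,d)=1$. Put $\eta=P^{-1/6}$. Split $(P,P']$ into $O(\eta^{-1}\log P')$ intervals $I\subseteq(N,(1+\eta)N]$ with $P\le N\le P'$. For $p\in I$, keep only $m\le M:=x/((1+\eta)N)$. The deleted pairs have $x/(1+\eta)<pm\le x$, so the error in Lemma~\ref{lem:ramare} is $O(xP^{-1/12})$.

Consider first the terms with $d=pk$. Since $p\nmid a_d$, the sum $c_d(pm-a_d)$ vanishes if $p\mid k$, and otherwise equals $-c_k(m-a_d\bar p)$, the inverse being taken modulo $k$. By \eqref{eq:F2} with $D/p$ in place of $D$, these terms contribute
\[
 \ll\sum_{p>P}\frac1p\Big(\frac xp\Big(\frac xp+\frac{D^2}{p^2}\Big)\Big)^{1/2}\ll\frac xP.
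\]

If $p\nmid d$, then $c_d(pm-a_d)=\sum_b^*\e(bm/d)\e(-a_db\bar p/d)$. By Cauchy--Schwarz, these terms contribute at most $D^{-1}(\Sigma_1\Sigma_2)^{1/2}$ for each $I$, where
\begin{align*}
 \Sigma_1&=\sum_{d\sim D}\sideset{}{^*}\sum_{b\bmod d}\Big|\sum_{m\le M}\alpha_m\e(bm/d)\Big|^2
 \ll\Big(\frac xN+D^2\Big)\frac xN,\\
 \Sigma_2&=\sum_{d\sim D}\sideset{}{^*}\sum_{b\bmod d}\Big|\sum_{p\in I,\ p\nmid d}f(p)\e(-a_db\bar p/d)\Big|^2
 \le\sum_{d\sim D}\sum_{p,p'\in I}|c_d(p-p')|.
\end{align*}
We have $|c_d(h)|\le(d,h)$ and $\sum_{d\le2D}\sum_{1\le h\le N}(d,h)\ll DN\log D$. Hence $\Sigma_2\ll D^2N+DN^2\log D$, and
\[
 D^{-1}(\Sigma_1\Sigma_2)^{1/2}
 \ll x\Big(\frac1N+\frac{\log D}D+\frac{D^2}x+\frac{DN\log D}x\Big)^{1/2}\ll xP^{-1/3}.
\]
Summing over $I$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:single}
Let $f\in\cM$, $1\le D\le\sqrt x$, and $K=\min\{D,\sqrt x/D\}$. Then
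\[
 \|T(f)\|_{D,1}\ll x\big(K^{-1/25}+(\log x)^{-1/5}\big).
\]
\end{lemma}

\begin{proof}
Put $P=\min\{K,(\log x)^5\}$ and $P'=\exp(P^{1/12})$. The left side is $O(x)$ by \eqref{eq:F2}, so we may assume that $P$ is large. Then $P<P'\le x^{1/4}$, and Lemma~\ref{lem:middle} bounds the contribution of $f_\cP$ by $O(xP^{-1/12})$. By \eqref{eq:sieve}, the function $f-f_\cP$ is nonzero at $O(xP^{-1/12}\log P)$ integers up to $x$. Cauchy--Schwarz and \eqref{eq:F2} bound its contribution by $O(xP^{-1/25})$.
\end{proof}

\section{Kloosterman fractions with arbitrary numerators}\label{sec:key}

In this section $\ell$ exceeds a large absolute constant, and
\[
 z=\exp(\ell),\qquad V,V'\ge\exp(\ell^2).
\]
By Mertens's theorem,
\begin{equation}\label{eq:mertens}
 0.99\log\ell\le\sum_{\ell^{10}<p\le z}\frac1p\le\log\ell.
\end{equation}
Call an integer $c$ \emph{admissible} if
\[
 \sum_{\ell^{10}<p\le z,\ p\nmid c}\frac1p\ge0.9\log\ell.
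\]
This condition places no restriction on the size of $c$.

\begin{proposition}\label{prop:key}
If $c$ is admissible and $\alpha,\beta,G$ are $1$-bounded sequences, then
\begin{equation}\label{eq:key}
 \sum_{\substack{v\le V,\ v'\le V'\\(v,v')=1}}\alpha_v\beta_{v'}G(vv')\,\e\Big(\frac{c\bar v}{v'}\Big)
 \ll VV'\ell^{-1/250}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\cR$ be the set of primes in $(\ell^{10},z]$ that do not divide $c$. Put $\cL=\sum_{p\in\cR}1/p$, so that $0.9\log\ell\le\cL\le\log\ell$, and put $Z=\exp(\ell^{1.01})$. Write $v=rt$, where $r$ is composed of primes of $\cR$ and $t$ has no prime factor in $\cR$. Write $v'=r't'$ in the same way.

We first discard $v$ unless
\begin{equation}\label{eq:typical}
 v>V/\ell,\qquad r\text{ is squarefree},\qquad r\le Z,\qquad\omega(r)\ge0.9\cL.
\end{equation}
The first two conditions exclude $O(V/\ell)$ integers. The third excludes $O(V\ell^{-0.01})$, by \eqref{eq:smoothpart}. By \eqref{eq:sieve}, the number of further integers excluded by the fourth is
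\[
 \ll0.9^{-0.9\cL}\sum_r0.9^{\omega(r)}\frac Vr\,e^{-\cL}
 \le V\exp\big(-(0.1+0.9\log0.9)\cL\big)\le V\ell^{-1/250},
\]
since $0.1+0.9\log0.9>0.005$. We discard $v'$ under the corresponding conditions. The total cost is acceptable. From now on $\alpha$ and $\beta$ vanish at discarded integers and beyond $V$ and $V'$, respectively.

Put $w=rr'$. The integers $r,t,r',t'$ are pairwise coprime, so
\[
 \frac{\bar v}{v'}\equiv\frac{\overline{wt}}{t'}+\frac{\overline{rtt'}}{r'}\pmod1.
\]
The first fraction and the value $G(vv')=G(wtt')$ depend only on $(w,t,t')$. The remaining sum is therefore at most $\sum_{\mathcal W}|I(w,t,t')|$ in modulus. Here $\mathcal W$ is the set of triples that arise from retained coprime pairs $(v,v')$, and
\[
 I(w,t,t')=\sum_{rr'=w}\alpha_{rt}\beta_{r't'}\,\e\Big(\frac{c\,\overline{rtt'}}{r'}\Big).
\]

Every triple in $\mathcal W$ has $w$ squarefree and
\[
 w\le Z^2,\qquad\omega(w)\ge1.8\cL,\qquad\frac V{Z\ell}<t\le V,\qquad t'\le\frac{VV'}{tw}.
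\]
Both $V/(Z\ell)$ and $VV'/(tw)$ exceed $z$. Thus \eqref{eq:sieve} gives $O(e^{-\cL}VV'/(tw))$ choices of $t'$, and also $\sum_t1/t\ll e^{-\cL}\ell^{1.01}$. Moreover
\[
 \sum_w\frac1w\le2^{-1.8\cL}\prod_{p\in\cR}\Big(1+\frac2p\Big)\le2^{-1.8\cL}e^{2\cL}.
\]
As $1.62\log2>1.12$, we conclude that
\begin{equation}\label{eq:few}
 |\mathcal W|\ll VV'\ell^{1.01}2^{-1.8\cL}\le VV'\ell^{-0.11}.
\end{equation}

We next show that
\begin{equation}\label{eq:second}
 \sum_{\mathcal W}|I(w,t,t')|^2\ll VV'.
\end{equation}
Extend the sum to all squarefree $w\le Z^2$ composed of primes of $\cR$, and to all coprime $t,t'$ free of these primes. Expand the square. The diagonal terms contribute at most $VV'$.

For two different factorizations $w=r_1r_1'=r_2r_2'$, write
\[
 c\Big(\frac{\bar r_1}{r_1'}-\frac{\bar r_2}{r_2'}\Big)=\frac bk
\]
in lowest terms. Then $k\mid w$. Some prime of $\cR$ divides exactly one of $r_1',r_2'$. It does not divide $c$, so it divides $k$. Hence $\ell^{10}<k\le Z^2$. The corresponding term has the form
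\begin{equation}\label{eq:offdiag}
 \sum_{\substack{t\le X,\ t'\le X'\\(t,t')=1}}A_tB_{t'}\,\e\Big(\frac{b\,\overline{tt'}}k\Big),
 \qquad X=\frac V{r_1},\quad X'=\frac{V'}{r_1'},
\end{equation}
where $A$ and $B$ are $1$-bounded and supported on integers coprime to $k$.

Remove the condition $(t,t')=1$ by M\"obius inversion over $\nu\mid(t,t')$. The terms $\nu>Z$ contribute $O(XX'/Z)$. For $\nu\le Z$ coprime to $k$, we have $X/\nu\ge k$, so each class modulo $k$ contains at most $2X/(\nu k)$ of the multiples $t$ of $\nu$. The same holds for $t'$. Group the terms by the classes of $\bar t$ and $\overline{t'}$. The matrix $(\e(bij/k))_{i,j\bmod k}$ has operator norm $\sqrt k$, so this $\nu$ contributes at most $4XX'\nu^{-2}k^{-1/2}$. Thus \eqref{eq:offdiag} is $O(\ell^{-5}VV'/w)$. All the off-diagonal terms together are
\[
 \ll\ell^{-5}VV'\sum_w\frac{4^{\omega(w)}}w\le\ell^{-5}e^{4\cL}VV'\le VV'.
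\]
This proves \eqref{eq:second}. By Cauchy--Schwarz and \eqref{eq:few}, $\sum_{\mathcal W}|I|\ll VV'\ell^{-0.055}$, which gives \eqref{eq:key}.
\end{proof}

\begin{lemma}\label{lem:pairs}
Let $y\ge z$, let $s,s'$ be coprime $y$-rough integers, and let $\delta\in\N$. Let $b,b'$ be integers such that $b'-b$ is admissible, and put
\[
 \mathcal B(v,v')=\{m\in\Z:\ m\equiv b\ (\delta sv),\ m\equiv b'\ (\delta s'v')\}.
\]
If $\alpha,\beta$ are $1$-bounded and supported on $y$-smooth integers, then for every $X>0$,
\[
 \sum_{\substack{v\le V,\ v'\le V'\\(v,v')=1}}\alpha_v\beta_{v'}\,\rho_X(\ind_{\mathcal B(v,v')})
 \ll VV'\ell^{-1/500}.
\]
\end{lemma}

\begin{proof}
If $c_0$ is admissible, so is $hc_0$ for $0<|h|\le\ell$. Take $H=\lceil\ell^{1/500}\rceil$ in Proposition~\ref{prop:Vaaler}. Apply Proposition~\ref{prop:key} with weights $\alpha,\beta$ to the approximating polynomial, and with weights $|\alpha|,|\beta|$ to the majorant. For every function $\Theta:\N\to\R$ this gives
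\begin{equation}\label{eq:psi}
 \sum_{\substack{v\le V,\ v'\le V'\\(v,v')=1}}\alpha_v\beta_{v'}\,\psi\Big(\Theta(vv')+\frac{c_0\bar v}{v'}\Big)
 \ll VV'\Big(H\ell^{-1/250}+\frac1H\Big)\ll VV'\ell^{-1/500}.
\end{equation}

The sets $\mathcal B(v,v')$ are empty unless $c=(b'-b)/\delta$ is an integer. In that case $\mathcal B(v,v')$ is the class of $m_0=b+\delta sv\,c\,\overline{sv}$ modulo $k=\delta ss'vv'$, the inverse being taken modulo $s'v'$. Therefore
\[
 \rho_X(\ind_{\mathcal B(v,v')})=\psi\Big(-\frac{m_0}k\Big)-\psi\Big(\frac{X-m_0}k\Big).
\]
Choose an integer $\sigma$ with $\sigma ss'\equiv1$ modulo every $y$-smooth number up to $V'$. Then
\begin{equation}\label{eq:phase}
 \frac{m_0}k=\frac bk+\frac{c\,\overline{sv}}{s'v'}
 \equiv\frac b{\delta ss'vv'}+\frac{c\,\overline{svv'}}{s'}+\frac{c\sigma\bar v}{v'}\pmod1.
\end{equation}
The first two terms on the right are functions of $vv'$, and so is $X/k$. A prime $p\le z$ dividing $c\sigma$ must divide $b'-b$, so $c_0=-c\sigma$ is admissible. Now apply \eqref{eq:psi} twice.
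\end{proof}

\section{The mechanism: where the saving comes from}\label{sec:mechanism}

This section is explanatory, and no proof depends on it.

\subsection{The barrier}
Two progressions with coprime moduli near $Q$ meet about $X/Q^2$ times in $[1,X]$, with an error $O(1)$. Summed over all pairs of moduli, the main terms have size $X$ and the errors have size $Q^2$. To pass $Q=\sqrt x$ one needs cancellation among the errors.

\subsection{The size of the residue}
By \eqref{eq:phase}, each error depends on a Kloosterman fraction and on a term $b/k$. For small $a$ the reciprocity law makes the extra phase slowly varying, and \cite{DFI,BC} give a power saving. For unrestricted $a$ we know nothing about that phase. We hold the product of the moduli fixed, which freezes it, and move small primes from one modulus to the other. By \eqref{eq:few} there are many ways to do so, and by \eqref{eq:second} the resulting fractions are nearly orthogonal.

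\subsection{The rough part of the modulus}
Only primes up to $z$ are moved. The classes modulo the rough parts $s$ and $s'$ enter only through the frozen phase, so they may be arbitrary. They must, however, stay the same while the small primes move. This is the reason for the inner sum in \eqref{eq:norm}.

\section{Prime-block estimates at the barrier}\label{sec:top}

Put $\kappa=10^{-6}$, and keep the notation of Section~\ref{sec:small}.

\begin{proposition}\label{prop:top}
Let $y$ exceed a large absolute constant, let $L\ge1$, and suppose that
\[
 y\le\exp(\sqrt{\log x}),\qquad x^{1/3}\le D\le L\sqrt x,\qquad2\le P<P'\le(\log y)^\kappa.
\]
Then $\|T(f_\cP)\|_{D,y}\ll LxP^{-1/5}$ for every $f\in\cM$.
\end{proposition}

\begin{proof}
The left side equals $\sum_{n\le x}f_\cP(n)F(n)$ for some $F$ as in \eqref{eq:F}, where now $a_d=a(s_y(d))$ depends only on the rough part of $d$, and $\gamma_d=0$ unless $(a_d,d)=1$. Put
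\[
 \ell=(\log y)^{1/4},\qquad z=\exp(\ell),\qquad U_0=\exp(\ell^3),\qquad U_1=\exp(\ell^{4+1/2000}).
\]
Then $P'\le\ell^{4\kappa}$ and $U_1\le\exp((\log x)^{3/5})$. We always write $d=us$ and $d'=u's'$ for the decompositions into $y$-smooth and $y$-rough parts, and $a=a(s)$, $a'=a(s')$.

\smallskip
\emph{Step 1: preliminary restrictions.}
By \eqref{eq:sieve}, the number of $d\sim D$ with $u<U_0$ is $O(D\log U_0/\log y)=O(D/\ell)$. By \eqref{eq:smoothpart}, the number with $u>U_1$ is $O(D\ell^{-1/2000})$. By Cauchy--Schwarz and \eqref{eq:F2}, these $d$ contribute $O(Lx\ell^{-1/4000})$, which is acceptable. We may thus assume that $\gamma_d=0$ unless $U_0\le u\le U_1$. The relevant $s$ then satisfy $D/U_1<s\le2D/U_0$, and \eqref{eq:sieve} gives
\begin{equation}\label{eq:sums}
 \sum_s\frac1s\ll\frac{\log U_1}{\log y}=\ell^{1/2000}.
\end{equation}

For $N=2^iP<P'$ with $i\ge0$, put $\cP_N=\cP\cap(N,2N]$ and $\omega_N=\omega_{\cP_N}$. Let $\theta_N(m)$ be the indicator of $\omega_N(m)\le\sqrt N$. Delete the pairs $(p,m)$ with $p\in\cP_N$ and $\theta_N(m)=0$. At most $x/\sqrt N$ integers $n\le x$ have $\omega_N(n)>\sqrt N$. So Lemma~\ref{lem:ramare} applies with $\eta\ll P^{-1/2}$, and its error is $O(LxP^{-1/4})$. Cauchy--Schwarz in $m$ bounds the rest by $\sum_N(x\Sigma_N/N)^{1/2}$, where
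\[
 \Sigma_N=\sum_{m\ge1}\theta_N(m)\Big|\sum_{p\in\cP_N,\ pm\le x}f(p)F(pm)\Big|^2.
\]
It is therefore enough to prove
\begin{equation}\label{eq:goal}
 \Sigma_N\ll L^2xN^{3/5}.
\end{equation}

Fix $N$ and write $\theta=\theta_N$. An integer has at most $\sqrt N+1$ representations $pm$ with $p\in\cP_N$ and $\theta(m)=1$. By \eqref{eq:F2}, the diagonal terms of $\Sigma_N$ are $O(L^2x\sqrt N)$. A pair $p_1\ne p_2$ contributes at most
\[
 X|\MM(\Phi)|+|\rho_X(\Phi)|,\qquad
 \Phi(m)=\theta(m)F(p_1m)\overline{F(p_2m)},\quad X=\frac x{\max\{p_1,p_2\}}.
\]
There are $O(N^2)$ such pairs, and $X\le x/N$.

\smallskip
\emph{Step 2: the mean value.}
The function $\theta$ has period $W=\prod_{p\in\cP_N}p$, which is $y$-smooth and satisfies $\log W\ll N$. By the Chinese remainder theorem, the mean of $\theta(m)c_d(p_1m-a)c_{d'}(p_2m-a')$ equals
\[
 \MM\big(\theta(m)c_u(p_1m-a)c_{u'}(p_2m-a')\big)\cdot\MM\big(c_s(p_1m-a)c_{s'}(p_2m-a')\big).
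\]
The first factor has modulus at most $uu'$. The second vanishes unless $s=s'$. In that case $a=a'$, and it equals $c_s(a(p_1-p_2))=\mu(s)$, because $(a,s)=1$ and $0<|p_1-p_2|\le y$. Hence
\[
 |\MM(\Phi)|\le U_1^2\sum_{s>D/U_1}s^{-2}\ll U_1^3/D\ll x^{-1/4},
\]
and the mean values contribute $O(x)$ to $\Sigma_N$.

\smallskip
\emph{Step 3: pairs of progressions.}
Expanding the Ramanujan sums gives
\begin{equation}\label{eq:expand}
 \rho_X(\Phi)=\sum_{d,d'\sim D}\gamma_d\overline{\gamma_{d'}}\sum_{j\mid d,\ j'\mid d'}
 \frac{\mu(j)\mu(j')}{jj'}\,\rho_X(\theta\ind_\cA),
\end{equation}
where
\[
 \cA=\{m\in\Z:\ p_1m\equiv a\ (d/j),\ p_2m\equiv a'\ (d'/j')\}.
\]
Put $\delta=(d/j,d'/j')$, $\Pi=jj'\delta$ and $k=dd'/\Pi$. Since $(a,d)=(a',d')=1$, the set $\cA$ is empty or is a \emph{reduced} class modulo $k$. Also $X/k\le x\Pi/(ND^2)$. For given $(j,j',\delta)$ there are at most $4D^2/(jj'\delta^2)$ pairs $(d,d')$, so
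\begin{equation}\label{eq:weight}
 \sum_{d,d'}\frac1{jj'}\le\frac{4D^2}{\Pi^2}.
\end{equation}
Suppose that each term with $Y_1\le\Pi\le Y_2$ is bounded by $A_1+A_2X/k$, where $Y_1\ge1$ and $Y_2\ge2$. Summing over $(j,j',\delta)$ and over $p_1,p_2$, we see that these terms contribute to $\Sigma_N$ at most
\begin{equation}\label{eq:rule}
 O\big(A_1N^2D^2Y_1^{-2/3}+A_2Nx(\log Y_2)^3\big).
\end{equation}

Put $Y=N^{10}$. For $\Pi>W^2Y$, periodicity gives $|\rho_X(\theta\ind_\cA)|\le W$, and \eqref{eq:rule} is $O(D^2)$.

For $Y<\Pi\le W^2Y$, use $0\le1-\theta\le\omega_N^8/N^4$. For any $t\in\N$, the set $\cA_t=\cA\cap t\Z$ is empty or is a class modulo $kt$, because $\cA$ is reduced. Expanding the eighth power and using $\sum_{p\in\cP_N}1/p\le1$, we get
\[
 \sum_{m\le X,\ m\in\cA}\omega_N(m)^8\ll\frac Xk+N^8,\qquad\MM(\omega_N^8\ind_\cA)\ll\frac1k.
\]
So $\rho_X(\theta\ind_\cA)\ll N^4+N^{-4}X/k$. Since $\log(W^2Y)\ll N$, the bound \eqref{eq:rule} is $O(D^2+x)$.

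For $\Pi\le Y$, use $0\le1-\theta\le\omega_N/\sqrt N$. This gives
\begin{align}
 |\rho_X(\theta\ind_\cA)-\rho_X(\ind_\cA)|
 &\le\frac1{\sqrt N}\sum_{t\in\cP_N}\Big(\sum_{m\le X}\ind_{\cA_t}(m)+X\MM(\ind_{\cA_t})\Big)\notag\\
 &\le\frac{2X}{k\sqrt N}+\frac1{\sqrt N}\sum_{t\in\cP_N}\rho_X(\ind_{\cA_t}).\label{eq:positive}
\end{align}
The remainders in the last sum carry no absolute values, so they can still cancel. By \eqref{eq:rule}, the first term of \eqref{eq:positive} contributes $O(x\sqrt N(\log N)^3)$, which is acceptable in \eqref{eq:goal}.

What remains is a combination of sums
\[
 J=\sum_{u,u'}\xi_u\xi'_{u'}\,\rho_X(\ind_{\cA_t}),
\]
in which $p_1,p_2,s,s',j,j',\delta$ and $t\in\{1\}\cup\cP_N$ are fixed. For $t=1$ the weights are $\gamma_{us}$ and $\overline{\gamma_{u's'}}$, and the coefficient of $J$ has modulus at most $1/(jj')$. For $t\in\cP_N$ the weights are $|\gamma_{us}|$ and $|\gamma_{u's'}|$, and the coefficient is $1/(jj'\sqrt N)$. The coefficients, summed over $t$, are thus $O(\sqrt N/(jj'))$.

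\smallskip
\emph{Step 4: cancellation in $J$.}
The integers $j,j',\delta$ are at most $Y\le y$, so they are $y$-smooth. The conditions on $u,u'$ therefore read
\[
 u=j\delta v,\qquad u'=j'\delta v',\qquad(v,v')=(s,s')=1.
\]
Here $v\le V:=2D/(j\delta s)$ and $v'\le V':=2D/(j'\delta s')$, and $V,V'\ge U_0/Y\ge\exp(\ell^2)$.

The set $\cA_t$ is empty unless $(tp_1,\delta v)=(tp_2,\delta v')=1$. We absorb these two conditions into the weights. Choose an integer $b$ with $tp_1b\equiv a$ modulo every integer up to $2D$ that is coprime to $tp_1$. Choose $b'$ in the same way from $tp_2$ and $a'$. Dividing the elements of $\cA_t$ by $t$, we find that
\[
 \rho_X(\ind_{\cA_t})=\rho_{X/t}(\ind_{\mathcal B(v,v')})
\]
in the notation of Lemma~\ref{lem:pairs}. A prime in $(\ell^{10},z]$ divides $b'-b$ if and only if it divides $a'p_1-ap_2$. So if $a'p_1-ap_2$ is admissible, that lemma gives
\begin{equation}\label{eq:J}
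 J\ll\frac{D^2}{ss'}\,\ell^{-1/500}.
\end{equation}
The bound \eqref{eq:J} also holds if the primes in $(\ell^{10},z]$ dividing $a$ have reciprocal sum at least $0.04\log\ell$. Indeed $(v,a)=1$ on the support of the weights, so \eqref{eq:sieve} then leaves only $O(V\ell^{-0.04})$ values of $v$. By \eqref{eq:sums}, all the sums $J$ covered by these two cases contribute
\[
 \ll N^2Y^3\sqrt N\,D^2\ell^{-1/500}\ell^{1/1000}\le N^{33}\ell^{-1/1000}D^2\le D^2.
\]

Call $(p_1,p_2)$ \emph{exceptional} for $(s,s')$ if neither case applies. By \eqref{eq:mertens}, the primes in $(\ell^{10},z]$ that divide $a'p_1-ap_2$ but not $a$ then have reciprocal sum at least $0.05\log\ell$. Suppose one such prime belongs to two pairs $(p_1,p_2)$ and $(p_3,p_4)$. It divides $a(p_1p_4-p_2p_3)$, does not divide $a$, and exceeds $4N^2$. Hence $p_1p_4=p_2p_3$. As $p_1\ne p_2$, the two pairs coincide. By \eqref{eq:mertens} again, each $(s,s')$ has at most $20$ exceptional pairs. For these we use $|\rho_X(\ind_{\cA_t})|\le1$. By \eqref{eq:weight}, their total contribution is $O(\sqrt ND^2)$.

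Since $D^2\le L^2x$, every contribution is within \eqref{eq:goal}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Throughout this section, $\eps=(\log L+\log_3y)/\log_2y$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The left side is trivially $O(x)$, so we may assume that $\eps$ is smaller than a suitable absolute constant. Then $y$ is large. Replace $y$ by $\min\{y,\exp(\sqrt{\log x})\}$. This does not decrease the left side, and it at most doubles $\eps$. Let $\cP_1$ and $\cP_2$ be the sets of primes in $(P_1,P_1']$ and $(P_2,P_2']$, where
\[
 P_1=(L\log_2y)^{25},\qquad P_1'=(\log y)^\kappa,\qquad P_2=(\log x)^{24},\qquad P_2'=x^{1/4}.
\]
Since $\eps$ is small, $P_1<P_1'$ and $2LP_1\le y$.

Let $g$ be the restriction of $f$ to the integers that have a prime factor in each of $\cP_1$ and $\cP_2$. Then
\begin{equation}\label{eq:g}
 g=f_{\cP_1}-(f-f_{\cP_2})_{\cP_1}=f_{\cP_2}-(f-f_{\cP_1})_{\cP_2},
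\end{equation}
and $g$ is also a signed sum of four functions in $\cM$. By \eqref{eq:sieve}, for $r\le2Q$ and $(a,r)=1$,
\[
 S(f-g;r,a)\ll\frac x{\varphi(r)}\Big(\frac{\log P_1}{\log P_1'}+\frac{\log P_2}{\log P_2'}\Big)\ll\frac{\eps x}{\varphi(r)}.
\]
Use this with $r=q$ and $r=u_R(q)$, noting that $r/\varphi(r)\le q/\varphi(q)$ for $r\mid q$. We obtain $E_R(f-g;q,a)\ll\eps x/\varphi(q)$, whose sum over $q\sim Q$ is $O(\eps x)$. It remains to treat $g$.

By \eqref{eq:ST},
\[
 E_R(g;q,a)=\sum_{d\mid q,\ d\nmid u_R(q)}\frac dq\,T(g;d,a),
\]
and every $d$ here exceeds $R$. Split into ranges $d\sim D$, where $D$ is a power of two with $R/2<D<2Q$. For each $d$ we have $\sum_{q\sim Q,\ d\mid q}d/q\le1$. So each range contributes at most $\|T(g)\|_{D,1}$.

For $P_2\le D\le\sqrt x/P_2$, use Lemma~\ref{lem:middle} and the second expression in \eqref{eq:g}. Each range contributes $O(x/(\log x)^2)$, and the total is $O(x/\log x)$.

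There are $O(\log_2x)$ other ranges with $D\le\sqrt x/P_1$. By Lemma~\ref{lem:single} and summation of geometric series, they contribute
\[
 \ll x\Big(R^{-1/25}+P_1^{-1/25}+\frac{\log_2x}{(\log x)^{1/5}}\Big)\ll x(R^{-1/25}+\eps).
\]

Finally let $D>\sqrt x/P_1$. Then $q/d\le2LP_1\le y$, so $s_y(q)=s_y(d)$. Such a range therefore contributes at most $\|T(g)\|_{D,y}$. Apply Proposition~\ref{prop:top}, with $2L$ in place of $L$, to the first expression in \eqref{eq:g}. There are $O(\log P_1)$ of these ranges, and their total is
\[
 \ll LxP_1^{-1/5}\log P_1\ll\frac x{\log_2y}\ll\eps x.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SW}]
Take $R=(\log_2y)^{25}$ and write $u=u_R(q)$. Let $\mathbb E_b$ denote the average over the reduced classes $b$ modulo $\lfloor2Q\rfloor!$. For every $r\le2Q$ we have $\Delta(f;r,a)=S(f;r,a)-\mathbb E_bS(f;r,b)$. Hence
\[
 \Delta(f;q,a)=E_R(f;q,a)-\mathbb E_bE_R(f;q,b)+\frac uq\,\Delta(f;u,a).
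\]
By Theorem~\ref{thm:main}, the first two terms contribute $O(\eps x)$. In the third, the moduli with $u\le\sqrt{\log x}$ contribute at most $Ax/\sqrt{\log x}$, since $\sum_{q\sim Q,\ u\mid q}u/q\le1$. By \eqref{eq:smoothpart}, there are $O(Q\log R/\log_2x)=O(\eps Q)$ other moduli. Each of these contributes $O(x/Q)$ trivially.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mu}]
We may assume that $x$ is large. Put $Q_0=\sqrt x/K$. By \eqref{eq:ST}, the left side of \eqref{eq:mu1} is at most
\[
 \sum_{d\le Q_0}\big(1+\log(Q_0/d)\big)\max_{(a,d)=1}|T(\mu;d,a)|.
\]
By the second identity in \eqref{eq:ST} and Proposition~\ref{prop:BV}, the terms with $d\le\sqrt x/(\log x)^B$ contribute $O(x/\log x)$. The others lie in ranges $d\sim2^{-i}Q_0$ with $1\le i\ll\log_2x$. By Lemma~\ref{lem:single} they contribute
\[
 \ll x\sum_ii\big((2^iK)^{-1/25}+(\log x)^{-1/5}\big)\ll x\big(K^{-1/25}+(\log x)^{-1/6}\big).
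\]
This proves \eqref{eq:mu1}.

For \eqref{eq:mu2}, take $y=x$ and $K=R=(\log_2x)^{25}$. The moduli $q\le\sqrt x/K$ are covered by \eqref{eq:mu1}. The rest lie in $O(\log L+\log_3x)$ dyadic ranges. In each we write
\[
 S(\mu;q,a)=E_R(\mu;q,a)+\frac uq\,S(\mu;u,a),\qquad u=u_R(q).
\]
The first term contributes $O(\eps x)$ by Theorem~\ref{thm:main}. Proposition~\ref{prop:BV} gives $S(\mu;u,a)\ll x/\log x$ for $u\le\sqrt{\log x}$, so the second term contributes $O(\eps x)$ as in the preceding proof. Summing over the ranges gives \eqref{eq:mu2}.
\end{proof}

\section{The logarithmic saving and an obstruction}\label{sec:limit}

The exponent $1/250$ in Proposition~\ref{prop:key} has not been optimized, but the saving cannot be more than a power of $\ell$.

\begin{proposition}
Let $\ell$ be large, $V=\exp(\ell^2)$ and $V'=2V$. For every integer $c$ there are $1$-bounded sequences $\alpha,\beta,G$ for which the sum in \eqref{eq:key} is $\gg VV'\ell^{-4}$.
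\end{proposition}

\begin{proof}
Let $\alpha$ and $\beta$ be the indicators of the primes in $(V/2,V]$ and in $(V,2V]$. On their supports the product $vv'$ determines $v$ and $v'$, so we may set $G(vv')=\e(-c\bar v/v')$. The sum then counts the pairs of primes, and the prime number theorem gives the claim.
\end{proof}

\begin{remark}
A power saving for the remainders in Lemma~\ref{lem:pairs} would therefore require more information about the first two terms of \eqref{eq:phase} than their dependence on $vv'$. This is a limitation of Proposition~\ref{prop:key}. It does not show that the range or the error term in Theorem~\ref{thm:main} is best possible.
\end{remark}

\section{Conclusion and future work}

The estimate \eqref{eq:question} holds for $Q\le\sqrt x(\log x)^{o(1)}$, with no restriction on the size of $a$ or on the factorization of the moduli. At the barrier, the class may moreover depend on the whole modulus apart from an arbitrarily short smooth part.

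Two problems remain open. The first is to take $y=1$ at $Q=\sqrt x$, that is, to choose the class separately for every modulus. The second term of \eqref{eq:phase} is then no longer a function of $vv'$, and our argument fails. The second is to prove \eqref{eq:question} for $Q=x^{1/2+\delta}$ with a fixed $\delta>0$.

\end{document}
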